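\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\proof}{\noindent{\bf Proof.}\ }
\newcommand{\prfe}{\hspace*{\fill}$\Box$\smallskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\epot}{E_{\rm pot}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Existence and nonlinear stability of rotating stars\\
with arbitrary distributions of entropy\\ and angular momentum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Steady states of the Euler-Poisson system can be constructed, and shown to be
stable, by minimizing the energy, provided the entropy is constant. We remove
this restriction for an ideal gas with adiabatic exponent $\gamma>4/3$. For
every joint distribution of entropy and squared specific angular momentum,
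with the entropy bounded below, we obtain a steady rotating star which has this
distribution. Nothing is assumed to be small. These stars satisfy the
Solberg-H\o iland condition, and they form a set which is nonlinearly stable
against axially symmetric perturbations. Every spherical star whose entropy
does not decrease outwards is nonlinearly stable against perturbations without
symmetry. The stability assertions hold as long as the perturbed solution
exists. The proofs adapt the reduction method and the compactness argument of
G.~Rein \cite{R1}.
\end{abstract}

\section{Introduction}

This paper deals with self-gravitating gas masses whose entropy varies from
point to point. They are described by the Euler-Poisson system
\begin{equation}\label{ep}
\begin{gathered}
\partial_t\rho+\dv(\rho u)=0,\qquad \partial_t\theta+u\cdot\nabla\theta=0,\\
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla p+\rho\nabla U=0,\\
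p=(\theta\rho)^\gamma,\qquad U=-\rho\ast\frac1{|\cdot|}
\end{gathered}
\end{equation}
on $\R^3$. Here $\rho$, $u$, $p$, $U$ denote density, velocity, pressure and
gravitational potential. The potential temperature $\theta=e^{s/\gamma}$ is an
increasing function of the specific entropy $s$, so that $p=e^s\rho^\gamma$.
Smooth solutions conserve the energy
\[
H=\int\Big(\frac12\rho|u|^2+\frac{p}{\gamma-1}\Big)dx+\epot(\rho),
\]
where
\[
\epot(\rho)=-\frac12\iint\frac{\rho(x)\rho(y)}{|x-y|}\,dx\,dy
=-\frac1{8\pi}\int|\nabla U|^2dx .
\]
Let $(r,\varphi,z)$ be cylindrical coordinates. In an axially symmetric flow
each particle keeps not only its value of $\theta$ but also that of
$\ell=\frac12(ru_\varphi)^2$. The distribution $\nu$ of the pair $(\theta,\ell)$
with respect to mass is therefore conserved. We minimize $H$ among all states
with a given distribution $\nu$.

For constant entropy there is an extensive theory. Rotating stars were obtained
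as minimizers by Auchmuty and Beals \cite{AB}, see also \cite{L}, and by
perturbation and continuation methods in \cite{JM,SW}. Rein \cite{R2} deduced
the nonlinear stability of non-rotating stars from the compactness theorem in
\cite{R1}, and Lin, Wang and Zhu \cite{LWZ} went beyond global minimizers. Luo
and Smoller \cite{LS} treated rotating stars, under hypotheses which keep the
angular momentum of the perturbed flow a fixed function of the mass inside
cylinders. Linear stability is studied in \cite{LW}, and Riesz interactions in
\cite{CCCY,Ch}. In all these papers the pressure is a function of the density.

Much less is known for variable entropy. Then $\nabla p/\rho$ need not be a
gradient, the angular velocity need not be constant on cylinders, and the
stationary problem does not reduce to one equation for $\rho$. Wu \cite{W}
solved the divergence of the stationary equations, and an inverse problem in
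which $\rho$ is prescribed. Jang, Strauss and Wu \cite{JSW} solved the full
stationary system for small angular velocity and small variation of the entropy.
They name the loss of variational structure as a main obstacle. The classical
stability criteria of Schwarzschild and of Solberg and H\o iland belong to the
linearized theory, cf.\ \cite{Le,T}. To our knowledge two problems have remained
open: to construct stars with prescribed entropy and rotation which are not
small, and to prove nonlinear stability for a star with variable entropy, even
a spherical one.

We solve both for $\gamma>4/3$. The starting point is the idea of \cite{R1},
where an energy-Casimir functional on phase space is minimized over the
velocity variable at each point of space, and minimizers of the reduced
functional are lifted back. For us the fibre over a point consists of the labels
$(\theta,\ell)$. In the next section we allow different labels to share a point
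and minimize over the volumes they occupy. We then show that a minimizer of the
reduced functional has only one label at almost every point, and that it lifts
to a steady state of (\ref{ep}). In the third section we prove that minimizing
sequences are compact, for every $\nu$. Scaling and a splitting of the Green's
function exclude vanishing, as in \cite{R1}. Scaling cannot compare two
different distributions, so we exclude the splitting of mass by cutting two
stars along suitable planes and stacking them. The last section contains the
stability theorem and the identification of all convectively stable spherical
stars as minimizers. It also gives a condition on $\nu$ under which the rotating
stars are classical solutions off the axis and the equatorial plane, with an
angular velocity that depends on $z$.

\section{Reduction of the energy functional}

We fix $\gamma>4/3$ and $\theta_\ast>0$, and treat two cases at once.
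\begin{itemize}
\item[(A)] All states are axially symmetric. The labels $\zeta=(\theta,\ell)$
range over $Z=[\theta_\ast,\infty[\times[0,\infty[$, we put
$\ell=\frac12(ru_\varphi)^2$ and $w=u-u_\varphi e_\varphi$, and a {\em shift} is
a translation along the $z$-axis.
\item[(N)] No symmetry is assumed. We put $\ell=0$, $w=u$ and
$Z=[\theta_\ast,\infty[\times\{0\}$, and a shift is any translation. All
restrictions concerning the axis are void.
\end{itemize}
A {\em fluid state} is a triple $S=(\rho,u,\theta)$ of measurable functions with
$\rho\ge0$, $\theta\ge\theta_\ast$ and $\rho,\ \rho|u|^2,\ p\in L^1(\R^3)$. Its
{\em distribution} is the image of $\rho\,dx$ under $x\mapsto\zeta(x)$.

Suppose that a unit volume is filled with a mixture in which the labels have the
mass distribution $\lambda$, and that the gas with label $\zeta$ has specific
volume $v(\zeta)$. Its internal energy per unit mass is
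$\theta^\gamma v^{1-\gamma}/(\gamma-1)$. By H\"older's inequality,
\begin{equation}\label{fibre}
\inf\left\{\int\frac{\theta^\gamma v^{1-\gamma}}{\gamma-1}\,d\lambda\ \Big|\
v>0,\ \int v\,d\lambda\le1\right\}=\frac{\sigma^\gamma}{\gamma-1},
\qquad \sigma=\int\theta\,d\lambda .
\end{equation}
The infimum is attained for $v=\theta/\sigma$, that is, when all components have
the same pressure $\sigma^\gamma$.

This leads to the following definitions. A {\em mixed state} is a finite Borel
measure $\mu=\mu_x(d\zeta)\,dx$ on $\R^3\times Z$, where in case (A) $\mu_x$
depends only on $(r,z)$. We write
\[
\rho_\mu(x)=\mu_x(Z),\qquad \sigma_\mu(x)=\int\theta\,d\mu_x,\qquad
\tau_\mu(x)=\int\ell\,d\mu_x,
\]
and define the reduced functional by
\[
\E(\mu)=\mathcal A(\mu)+\epot(\rho_\mu),\qquad
\mathcal A(\mu)=\int\Big(\frac{\sigma_\mu^\gamma}{\gamma-1}
+\frac{\tau_\mu}{r^2}\Big)dx .
\]
For a finite Borel measure $\nu$ on $Z$, let $\F_\nu$ be the convex set of mixed
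states with marginal $\nu$ on $Z$ and $\mathcal A(\mu)<\infty$, and let
\[
e(\nu)=\inf_{\F_\nu}\E .
\]
Since $\rho_\mu\le\sigma_\mu/\theta_\ast$, we have $\rho_\mu\in L^1\cap L^\gamma$
for $\mu\in\F_\nu$, and $\epot(\rho_\mu)$ is finite. A fluid state $S$ defines the
mixed state $\mu_S=\rho(x)\delta_{\zeta(x)}\,dx$. Finally, we put
\[
\Pi=\frac{\gamma}{\gamma-1}\,\sigma^{\gamma-1}.
\]
For a fluid state, $\sigma=\theta\rho$, and $\Pi$ is an increasing function of $p$.

\begin{theorem}\label{reduce}
Let $\nu\neq0$ be a finite Borel measure on $Z$.
\begin{itemize}
\item[{\rm (a)}] If a fluid state $S$ has distribution $\nu$, then
$\mu_S\in\F_\nu$ and
\[
H(S)=\E(\mu_S)+\frac12\int\rho|w|^2dx .
\]
\item[{\rm (b)}] Let $\mu$ minimize $\E$ on $\F_\nu$. Then $\mu=\mu_S$ for a fluid
state $S$ with $u=r^{-1}\sqrt{2\ell}\,e_\varphi$. The functions $\rho$, $u$, $p$ are
bounded, $p$ is locally Lipschitz off the axis, and $S$ is a stationary solution of
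{\rm(\ref{ep})}, written in conservation form, in the sense of distributions. For
almost all $x,y$ in $\{\rho>0\}$,
\begin{equation}\label{hoiland}
\big(\theta(x)-\theta(y)\big)\big(\Pi(x)-\Pi(y)\big)
+\big(\ell(x)-\ell(y)\big)\Big(\frac1{r(x)^2}-\frac1{r(y)^2}\Big)\le0 .
\end{equation}
If $\nu$ has compact support, then so has $\rho$.
\item[{\rm (c)}] The state $S$ in {\rm (b)} minimizes $H$ among all fluid states
with distribution $\nu$, and $H(S)=e(\nu)$.
\end{itemize}
\end{theorem}

\noindent{\bf Remark.} Inequality (\ref{hoiland}) is a global form of the
Solberg-H\o iland criterion. Where the state is smooth it implies
\[
-(\xi\cdot\nabla\theta)(\xi\cdot\nabla\Pi)+2r^{-3}\xi_r\,(\xi\cdot\nabla\ell)\ge0
\]
for all meridional displacements $\xi$, cf.\ \cite{T}. For constant $\theta$ this is
Rayleigh's criterion, and for $\ell=0$ it is Schwarzschild's.

\smallskip
The proof of the theorem rests on two lemmas. In both, $\mu$ is a minimizer,
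$\rho,\sigma,\Pi,U$ are the quantities it induces, and
\[
W(x,\zeta)=\theta\,\Pi(x)+\frac{\ell}{r^2}+U(x).
\]

\begin{lemma}\label{el}
There is a bounded, concave function $B\le0$ on $Z$, nondecreasing in both
variables, such that
\begin{equation}\label{euler}
W(x,\zeta)\ge B(\zeta)\ \text{ for $r>0$, $\zeta\in Z$},\qquad W=B\ \ \mu\text{-a.e.}
\end{equation}
The functions $\rho$ and $\sigma$ are bounded, and $U\in C^1(\R^3)$ vanishes at
infinity. Here $\Pi$ stands for the representative
\begin{equation}\label{pi}
\Pi(x)=\sup_{\zeta\in Z}\frac1\theta\Big(B(\zeta)-\frac{\ell}{r^2}-U(x)\Big)_+ ,
\end{equation}
which is locally Lipschitz off the axis with $|\nabla\Pi|\le C(1+1/r)$.
\end{lemma}

\proof
For $\mu'\in\F_\nu$ we differentiate $\E((1-t)\mu+t\mu')$ at $t=0$ and find
\begin{equation}\label{first}
\int W\,d(\mu'-\mu)\ge0 .
\end{equation}
All terms are finite by the H\"older and Hardy-Littlewood-Sobolev inequalities.

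Let $\mathcal D$ be the following countable family of probability densities. In
case (A) it consists of the normalized indicator functions of the solid tori
generated by closed discs in the half plane $r>0$ with rational center and radius.
In case (N) we take balls instead of tori. Define
\[
W_\phi(\zeta)=\int W(x,\zeta)\phi(x)\,dx,\qquad
B(\zeta)=\inf_{\phi\in\mathcal D}W_\phi(\zeta).
\]
Each $W_\phi$ is affine and nondecreasing, so $B$ is concave, nondecreasing and
Borel measurable. Lebesgue's differentiation theorem, applied to $\Pi$, $r^{-2}$
and $U$, shows that for almost every $x$ we have $W(x,\zeta)\ge B(\zeta)$ for all
$\zeta$.

Suppose that $\mu(\{W>B\})>0$. Then there are $\phi\in\mathcal D$ and a compact set
$K\subset Z$ such that
\[
G=\{(x,\zeta)\mid \zeta\in K,\ W(x,\zeta)>W_\phi(\zeta)\}
\]
has positive measure. Let $\nu_G$ be the marginal of $\mu|_G$ on $Z$. The state
$\mu'=\mu-\mu|_G+\phi\,dx\otimes\nu_G$ belongs to $\F_\nu$, and
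$\int W\,d(\mu'-\mu)=\int_G(W_\phi-W)\,d\mu<0$. This contradicts (\ref{first}).
Hence $W=B$ $\mu$-a.e.

Since $\Pi\in L^{\gamma/(\gamma-1)}$, the set $\{r>1/\epsilon,\ \Pi<\epsilon\}$ has
positive measure for every $\epsilon>0$. As $U\le0$, it follows that $B\le0$.
Therefore
\begin{equation}\label{bound}
\theta\,\Pi+\ell/r^2\le|U|\quad\mu\text{-a.e.}
\end{equation}
Where $\rho=0$ we have $\Pi=0$, so
$\theta_\ast\rho\le\sigma\le C|U|^{1/(\gamma-1)}$ almost everywhere. Now
$\rho\in L^{4/3}$ gives $U\in L^{12}$, hence $\rho\in L^{12(\gamma-1)}$, where
$12(\gamma-1)>4$. Thus $U\in C^1$, $U$ and $\nabla U$ are bounded, and $U$ vanishes
at infinity. It follows that $\rho$ and $\sigma$ are bounded and that
$B\ge-\|U\|_\infty$.

The inequalities $W\ge B$ and $\Pi\ge0$ give ``$\ge$'' in (\ref{pi}) almost
everywhere. Equality holds where $\rho>0$ because $W=B$ $\mu$-a.e., and where
$\rho=0$ because $\Pi=0$ there. Wherever one of the functions in the supremum is
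positive, we have $\ell/r^2\le\|U\|_\infty$, so its gradient is bounded by
$(2\|U\|_\infty/r+\|\nabla U\|_\infty)/\theta_\ast$. The supremum inherits this
bound. With this representative of $\Pi$, the inequality $W\ge B$ holds for every
$x$ off the axis.
\prfe

\begin{lemma}\label{reflect}
After a shift, $\rho$ is even in $z$ and nonincreasing in $|z|$, and
$z\,\partial_zU>0$ for $z\neq0$. In case {\rm (N)}, $\rho$ is spherically symmetric
and nonincreasing in $|x|$ after a shift.
\end{lemma}

\proof
We use polarization, cf.\ \cite{BS}. For $a\in\R$ let $\bar x$ be the mirror image
of $x$ in the plane $z=a$. On $D=\{z>a\}$ put $f_a(x)=\rho(x)-\rho(\bar x)$ and
$g_a(x)=\rho(x)+\rho(\bar x)$. With $k=|x-y|^{-1}$ and $\bar k=|x-\bar y|^{-1}<k$,
\[
-4\epot(\rho)=\int_D\int_D\Big(g_a(x)g_a(y)(k+\bar k)+f_a(x)f_a(y)(k-\bar k)\Big)dx\,dy .
\]
Exchange $\mu_x$ and $\mu_{\bar x}$ for those $x\in D$ where $f_a(x)<0$. This does
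not change $\nu$, $\mathcal A$ or $g_a$, and it replaces $f_a$ by $|f_a|$. By
minimality, $f_a\ge0$ a.e.\ or $f_a\le0$ a.e.

After a shift the plane $z=0$ bisects the mass. Then $\int_Df_0=0$, so $f_0=0$. For
$a>0$ we have $\int_Df_a\le0$, so $f_a\le0$. This gives the symmetry and the
monotonicity. Moreover $f_a\neq0$ for $a>0$, since otherwise $\rho$ would be
periodic in $z$. For $x$ in the plane $z=a$ it follows that
\[
\partial_zU(x)=-\int_Df_a(y)\,\frac{y_3-a}{|x-y|^3}\,dy>0 .
\]
In case (N) the argument applies to every direction. Three orthogonal planes of
symmetry meet in a center of symmetry. Every plane through this point bisects the
mass and is therefore a plane of symmetry.
\prfe

\noindent{\bf Proof of Theorem~\ref{reduce}.}
Part (a) follows from the definitions, and (c) follows from (a) and (b).

{\em The minimizer is not mixed.} Let $x$ be a point off the axis where $\Pi$ is
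differentiable and $W(x,\cdot)=B$ holds $\mu_x$-a.e. Almost every point is of this
kind. For $\mu_x$-almost every $\zeta$, the function $W(\cdot,\zeta)$ attains its
minimum at $x$ by (\ref{euler}). Hence
\begin{equation}\label{force}
\theta\,\nabla\Pi(x)+\nabla U(x)=\frac{2\ell}{r^3}\,e_r .
\end{equation}
By Lemma~\ref{reflect}, $\partial_zU\neq0$ off one plane. So the $z$-component of
(\ref{force}) determines $\theta$, and then the radial component determines $\ell$.
Thus $\mu_x=\rho(x)\delta_{\zeta(x)}$ for almost every $x$. We put $u=0$ and
$\zeta=(\theta_\ast,0)$ where $\rho=0$. By (\ref{bound}), $u$ is bounded.

{\em The stationary equations.} The pressure $p=\sigma^\gamma$ is a $C^1$ function
of $\Pi$, and $\nabla p=\sigma\nabla\Pi$. Multiplying (\ref{force}) by $\rho$ gives
\[
\nabla p+\rho\nabla U=\frac{\rho u_\varphi^2}{r}\,e_r\quad\text{a.e.}
\]
Since $p$ is bounded and $|\nabla p|\le C(1+1/r)$, we have
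$p\in W^{1,1}_{\rm loc}(\R^3)$. For bounded, axially symmetric $q$ the identities
$\dv(q\,e_\varphi)=0$ and $\dv(q\,e_\varphi\otimes e_\varphi)=-q\,e_r/r$ hold in the
sense of distributions on $\R^3$. They yield the momentum equation and the
conservation laws for $\rho$, $\theta\rho$ and the energy.

{\em The inequality {\rm(\ref{hoiland})}.} By (\ref{euler}),
\[
W(x,\zeta(x))+W(y,\zeta(y))\le W(y,\zeta(x))+W(x,\zeta(y)),
\]
and the terms containing $U$ cancel.

{\em Compact support.} Let $\theta\le\theta^+$ and $\ell\le\ell^+$ on the support of
$\nu$, and let $M=\nu(Z)$. Then $\int\sigma\le\theta^+M$. So
$\sigma\le CR^{-3}$ on a subset of $\{R\le r\le2R,\ |z|\le R\}$ of positive measure.
If $R$ is large, then $U\le-M/(8R)$ on this set, and
\[
B(\theta^+,\ell^+)\le CR^{-3(\gamma-1)}+\ell^+R^{-2}-\frac{M}{8R}<0,
\]
because $3(\gamma-1)>1$. On $\{\rho>0\}$ we have $U\le W=B\le B(\theta^+,\ell^+)$.
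Since $U$ vanishes at infinity, this set is bounded.
\prfe

\noindent{\bf Remark.} The view of a rotating equilibrium as a state of least energy
among adiabatic rearrangements is old, cf.\ \cite{T}, and it has been used to
compute stars numerically \cite{YFY}. In semi-geostrophic theory, where there is no
self-gravitation, a related principle was made rigorous by optimal transport with
the weighted density $\theta\rho$, see \cite{CM}. Our mixed states are transport
plans in the sense of Kantorovich, and the use of (\ref{force}) is the familiar
twist argument. Self-gravitation makes the functional nonconvex, and the twist
condition $\partial_zU\neq0$ has to be proved rather than assumed.

\section{Concentration-compactness and existence of minimizers}

Convergence of measures will mean convergence against bounded continuous functions.
In view of the stability question we let the distribution vary along the sequence.

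\begin{theorem}\label{ccp}
Let $\nu\neq0$ be a finite Borel measure on $Z$. Then $-\infty<e(\nu)<0$, and the
infimum is attained. More precisely, let $\nu_k\to\nu$ and $\mu_k\in\F_{\nu_k}$ with
\[
\limsup_{k\to\infty}\E(\mu_k)\le e(\nu).
\]
Then $\E(\mu_k)\to e(\nu)$. Moreover, there is a minimizer $\mu\in\F_\nu$ such that,
along a subsequence and after shifts,
\[
\|\rho_{\mu_k}-\rho_\mu\|_1+\|\sigma_{\mu_k}-\sigma_\mu\|_\gamma
+\big\|(\tau_{\mu_k}-\tau_\mu)/r^2\big\|_1
+\|\nabla U_{\mu_k}-\nabla U_\mu\|_2\to0 .
\]
\end{theorem}

Together with Theorem~\ref{reduce}, this yields a steady star for every $\nu$. The
proof is divided into five lemmas.

\begin{lemma}\label{lower}
If $\nu(Z)\le M$ and $\mu\in\F_\nu$, then $\E(\mu)\ge\frac12\mathcal A(\mu)-C$, where
$C$ depends only on $M$, $\gamma$ and $\theta_\ast$.
\end{lemma}

\proof
By the Hardy-Littlewood-Sobolev inequality and interpolation,
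\[
-\epot(\rho_\mu)\le C\|\rho_\mu\|_{6/5}^2
\le C\Big(\int\sigma_\mu^\gamma\,dx\Big)^{1/(3(\gamma-1))},
\]
and the exponent is less than one.
\prfe

For $M,\eta>0$ and a compact set $K\subset Z$ let
\[
\N=\N(M,\eta,K)=\{\nu\mid\nu(Z)\le M,\ \nu(K)\ge\eta\}.
\]
The constants in the next three lemmas depend on $M,\eta,K$, but not on $\nu\in\N$.

\begin{lemma}\label{scaling}
\begin{itemize}
\item[{\rm (a)}] For all finite measures, $\F_\nu\neq\emptyset$, $e(\nu)\le0$, and
\[
e(\nu_1+\nu_2)\le e(\nu_1)+e(\nu_2).
\]
\item[{\rm (b)}] There is $\kappa>0$ such that $e(\nu)\le-\kappa$ for all $\nu\in\N$.
\end{itemize}
\end{lemma}

\proof
Let $\phi$ be the uniform probability density on $\{1<r<2,\ |z|<1\}$, and let
$\phi_b(x)=b^3\phi(bx)$. If $\lambda$ is a measure on a compact set $K\subset Z$ with
$\lambda(K)\le M$, then $\mu=\phi_b\,dx\otimes\lambda$ satisfies
\begin{equation}\label{scale}
\mathcal A(\mu)\le C_{K,M}\big(b^{3(\gamma-1)}+b^2\big),\qquad
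\epot(\rho_\mu)=b\,\lambda(K)^2\epot(\phi).
\end{equation}
Given $\nu$ and $\epsilon>0$, divide $Z$ into bounded Borel sets $K_i$, $i\ge1$. Put
$\nu|_{K_i}$ on $\phi_{b_i}$, where $b_{i+1}\le b_i/2$ and $b_i$ is so small that this
piece has $\mathcal A\le2^{-i}\epsilon$. The supports are disjoint, so the sum lies in
$\F_\nu$ and has energy at most $\epsilon$.

Next let $\mu^i\in\F_{\nu_i}$, and add to $\mu^1$ a copy of $\mu^2$ which is shifted by
$te_z$. As $t\to\infty$, $\mathcal A$ of the sum tends to
$\mathcal A(\mu^1)+\mathcal A(\mu^2)$, and the mutual potential energy is negative.
This proves (a).

By (a), $e(\nu)\le e(\nu|_K)$. Part (b) now follows from (\ref{scale}) with
$\lambda=\nu|_K$ and $b$ small, since $3(\gamma-1)>1$ and $\epot(\phi)<0$.
\prfe

\begin{lemma}\label{lump}
There are $\delta,R_0>0$ with the following property. If $\nu\in\N$, $\mu\in\F_\nu$ and
$\E(\mu)\le e(\nu)+\kappa/2$, then after a shift
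\begin{equation}\label{core}
\int_{|x|<R_0}\rho_\mu\,dx\ge\delta .
\end{equation}
\end{lemma}

\proof
We have $-2\epot(\rho_\mu)\ge\kappa$, and $\|\rho_\mu\|_{4/3}\le C$ by
Lemma~\ref{lower}. As in \cite{R1} we split the Green's function at the distances
$1/R$ and $R>1$. By Young's inequality,
\[
\kappa\le\Big(\frac{4\pi}{R}\Big)^{1/2}\|\rho_\mu\|_{4/3}^2
+RM\sup_{a\in\R^3}\int_{|x-a|<R}\rho_\mu\,dx+\frac{M^2}{R}.
\]
For a suitable fixed $R$, some ball of radius $R$ thus contains a mass of at least
$\delta>0$. This settles case (N). In case (A) every rotated copy of the ball
contains the same mass, so at most $M/\delta$ copies are pairwise disjoint. Hence the
distance of the ball from the axis is bounded, and a shift along the axis suffices.
\prfe

To cut a state into two parts we average over the position of the cut, a device which
we learned from \cite{FKN}. Let $\psi$ be one of the functions $\pm z$ and $|x|$. Let
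$\mu^{<a}$ and $\mu^{>a}$ be the restrictions of $\mu$ to $\{\psi<a\}$ and
$\{\psi>a\}$. Then
\begin{equation}\label{cut}
\E(\mu)=\E(\mu^{<a})+\E(\mu^{>a})-X(a),\qquad
X(a)=\iint_{\psi(x)<a<\psi(y)}\frac{\rho_\mu(x)\rho_\mu(y)}{|x-y|}\,dx\,dy .
\end{equation}
Since $|\psi(x)-\psi(y)|\le|x-y|$, Fubini's theorem gives, for a state of mass at
most $M$,
\begin{equation}\label{average}
\int_\R X(a)\,da\le\frac{M^2}{2}.
\end{equation}

\begin{lemma}\label{strict}
There is $\kappa'>0$ such that
\[
e(\nu_1+\nu_2)\le e(\nu_1)+e(\nu_2)-\kappa',\qquad \nu_1,\nu_2\in\N .
\]
\end{lemma}

\proof
Take $\mu_i\in\F_{\nu_i}$ with $\E(\mu_i)\le e(\nu_i)+\epsilon$, where
$\epsilon\le\kappa/2$, and shift them so that (\ref{core}) holds. We cut $\mu_1$ with
$\psi=z$ and $\mu_2$ with $\psi=-z$. Put $R_1=R_0\exp(8M^2/\delta^2)$. By
(\ref{average}) there is $a\in[R_0,R_1]$ with
\[
X_1(a)+X_2(a)\le\frac{\delta^2}{8a},
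\]
because the integral of the right hand side over $[R_0,R_1]$ equals $M^2$.

Let $\tilde\mu$ be the sum of $\mu_1^{<a}$ and of $\mu_2^{<a}$ shifted by $2ae_z$. The
first part lies in $\{z<a\}$ and the second in $\{z>a\}$. Each contains a ball of
radius $R_0$ with mass at least $\delta$, and points of the two balls are at most
$4a$ apart. Hence
\[
\E(\tilde\mu)\le\E(\mu_1^{<a})+\E(\mu_2^{<a})-\frac{\delta^2}{4a}.
\]
By Lemma~\ref{scaling}\,(a) and (\ref{cut}),
\begin{align*}
e(\nu_1+\nu_2)&\le\E(\tilde\mu)+\E(\mu_1^{>a})+\E(\mu_2^{>a})\\
&\le\E(\mu_1)+\E(\mu_2)+X_1(a)+X_2(a)-\frac{\delta^2}{4a}\\
&\le e(\nu_1)+e(\nu_2)+2\epsilon-\frac{\delta^2}{8R_1}.
\end{align*}
We let $\epsilon\to0$.
\prfe

We will use the following semicontinuity property. Suppose that $\mu_k\to\mu$ for
mixed states with $\mathcal A(\mu_k)$ bounded. The functions $\theta$ and $\ell/r^2$
are increasing limits of bounded continuous functions. Therefore
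\begin{equation}\label{lsc}
\sigma_\mu\le\text{every weak $L^\gamma$ limit point of }(\sigma_{\mu_k}),\qquad
\int\frac{\tau_\mu}{r^2}\,dx\le\liminf_{k\to\infty}\int\frac{\tau_{\mu_k}}{r^2}\,dx .
\end{equation}

\begin{lemma}\label{tight}
Let $\nu_k\to\nu\neq0$, $\mu_k\in\F_{\nu_k}$ and $\E(\mu_k)-e(\nu_k)\to0$. Along a
subsequence and after shifts, $\mu_k\to\mu$ for some $\mu\in\F_\nu$, and
\[
\nabla U_{\mu_k}\to\nabla U_\mu\ \text{ in }L^2,\qquad
\E(\mu)\le\liminf_{k\to\infty}\E(\mu_k).
\]
\end{lemma}

\proof
The measures $\nu_k$ are tight and have mass at most some $M$. For large $k$ they lie
in one class $\N$, so we may assume (\ref{core}) for $\mu_k$.

Let $0<\epsilon<\delta$. Choose a compact set $K$ with
$\nu_k(Z\setminus K)\le\epsilon/2$ for all $k$. Let $\kappa'$ be the constant of
Lemma~\ref{strict} for $\N(M,\epsilon/2,K)$, and put $L=M^2/\kappa'$. Suppose that
$\rho_{\mu_k}$ has mass at least $\epsilon$ in $\{|x|>R_0+L\}$. We cut $\mu_k$ with
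$\psi=|x|$. By (\ref{average}) there is $a\in[R_0,R_0+L]$ with $X(a)\le\kappa'/2$. Both
parts have mass at least $\epsilon$, so their marginals on $Z$ belong to
$\N(M,\epsilon/2,K)$. By (\ref{cut}) and Lemma~\ref{strict},
\[
\E(\mu_k)\ge e(\nu_k)+\kappa'-\kappa'/2 .
\]
This is impossible for large $k$. Hence the sequence $(\rho_{\mu_k})$ is tight.

By Prokhorov's theorem, a subsequence of $(\mu_k)$ converges to a measure $\mu$ with
marginal $\nu$, which is axially symmetric in case (A). By Lemma~\ref{lower},
$\mathcal A(\mu_k)$ is bounded. So $\rho_{\mu_k}$ converges weakly in $L^\gamma$ to the
spatial marginal of $\mu$, and $\mu$ is a mixed state. By (\ref{lsc}), $\mu\in\F_\nu$
and $\mathcal A(\mu)\le\liminf\mathcal A(\mu_k)$. Finally, if a sequence of densities
is tight, bounded in $L^1$, and weakly convergent in $L^\gamma$ with $\gamma>4/3$, then
the induced fields converge strongly in $L^2$, see \cite[Section~3]{R1}.
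\prfe

\noindent{\bf Proof of Theorem~\ref{ccp}.}
The bounds on $e(\nu)$ are contained in Lemmas~\ref{lower} and~\ref{scaling}. Applying
Lemma~\ref{tight} to almost minimizers for $\nu_k$, along a subsequence which realizes
the lower limit, we find $e(\nu)\le\liminf e(\nu_k)$. For the sequence in the theorem it
follows that $\E(\mu_k)\to e(\nu)$ and $\E(\mu_k)-e(\nu_k)\to0$. So Lemma~\ref{tight}
applies to it, and the limit $\mu$ is a minimizer. The choice $\nu_k=\nu$ proves that
minimizers exist.

It remains to prove the strong convergence. We write $\rho_k=\rho_{\mu_k}$,
$\rho=\rho_\mu$, and so on. Since $\mathcal A(\mu_k)\to\mathcal A(\mu)$, (\ref{lsc})
shows that
\begin{equation}\label{norms}
\|\sigma_k\|_\gamma\to\|\sigma\|_\gamma,\qquad
\int\frac{\tau_k}{r^2}\,dx\to\int\frac{\tau}{r^2}\,dx ,
\end{equation}
and that $\sigma$ is the only weak limit point of $(\sigma_k)$. By uniform convexity,
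$\sigma_k\to\sigma$ in $L^\gamma$.

By Theorem~\ref{reduce}, $\mu_x=\rho(x)\delta_{\zeta(x)}$. We claim that
\[
\int\min\{1,|\zeta-\zeta(x)|\}\,d\mu_k(x,\zeta)\to0 .
\]
If the function $\zeta(\cdot)$ is continuous, this follows from $\mu_k\to\mu$. In
general we approximate it locally in measure by continuous functions. The error is
small uniformly in $k$, because $(\rho_k)$ is tight and bounded in $L^\gamma$.

Hence there are $\epsilon_k\to0$ such that the restriction $\mu_k'$ of $\mu_k$ to
$\{|\zeta-\zeta(x)|\le\epsilon_k\}$ satisfies $\|\rho_k-\rho_k'\|_1\to0$. In particular
$\mu_k'\to\mu$. Since $\mu_k'\le\mu_k$, (\ref{lsc}) implies that (\ref{norms}) holds for
$\mu_k'$ as well. Therefore $\sigma_k'\to\sigma$ in $L^\gamma$ and
$\|(\tau_k-\tau_k')/r^2\|_1\to0$. Along a subsequence, $\sigma_k'\to\sigma$ a.e. The
inequalities
\[
|\sigma_k'-\theta(x)\rho_k'|\le\epsilon_k\rho_k',\qquad
|\tau_k'-\ell(x)\rho_k'|\le\epsilon_k\rho_k'
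\]
then give $\rho_k'\to\rho$ and $\tau_k'\to\tau$ a.e. The nonnegative functions
$\rho_k'$ and $\tau_k'/r^2$ converge together with their integrals, so they converge in
$L^1$.
\prfe

\section{Stability, spherical stars, regularity}

Global existence for (\ref{ep}) is not known in the generality needed here. As in
\cite{R2,LS}, we therefore prove stability for every solution which respects the
conservation laws, for as long as it exists. We call a solution $S(t)$, $0\le t<T$,
{\em admissible} if each $S(t)$ is a fluid state with $\int\rho(\theta+\ell)\,dx<\infty$,
and if
\begin{equation}\label{adm}
H(S(t))\le H(S(0)),\qquad
\int\rho\,\chi(\theta,\ell)\,dx\,\Big|_{t}\ge\int\rho\,\chi(\theta,\ell)\,dx\,\Big|_{0}
\end{equation}
for all bounded, continuous, concave $\chi$ on $Z$ which are nondecreasing in both
variables. The choice $\chi=\pm1$ gives conservation of mass. For smooth solutions with
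sufficient decay, (\ref{adm}) holds with equality. Shocks are allowed, since a particle
which crosses a shock gains entropy and keeps its angular momentum. In case (N) the
second condition is the integrated form of Harten's entropy inequalities \cite{H}.

Let $\mathcal M_\nu$ be the set of steady states which Theorem~\ref{reduce}\,(b)
associates with the minimizers in $\F_\nu$. It is invariant under shifts. For a fluid
state $S$ and $S_0\in\mathcal M_\nu$ we put
\begin{align*}
d(S,S_0)={}&\|\rho-\rho_0\|_1+\|p-p_0\|_1+\|\nabla U-\nabla U_0\|_2\\
&+\big\|(\rho\ell-\rho_0\ell_0)/r^2\big\|_1+\int\rho|w|^2dx .
\end{align*}
In case (A) the fourth term is $\frac12\|\rho u_\varphi^2-\rho_0u_{0,\varphi}^2\|_1$. If
$u_\varphi\ge0$, it controls $\|\sqrt\rho\,u_\varphi-\sqrt{\rho_0}\,u_{0,\varphi}\|_2^2$.

\begin{theorem}\label{stable}
Let $S_0\in\mathcal M_\nu$ and $\epsilon>0$. There is $\delta>0$ such that every
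admissible solution with $d(S(0),S_0)<\delta$ satisfies
\[
\inf_{S_1\in\mathcal M_\nu}d(S(t),S_1)<\epsilon,\qquad0\le t<T .
\]
\end{theorem}

The perturbation need not have the mass or the distribution of $S_0$.

\smallskip
\proof
Otherwise there are admissible solutions $S_k$ and times $t_k$ such that
$d(S_k(0),S_0)\to0$, while $S_k(t_k)$ has distance at least $\epsilon$ from
$\mathcal M_\nu$. Clearly $H(S_k(0))\to e(\nu)$. Along a subsequence, the initial values
of $\rho$, $p$ and $\rho\ell$ converge a.e., so the initial labels converge a.e.\ on
$\{\rho_0>0\}$. Hence the distribution $\nu_k$ of $S_k(0)$ converges to $\nu$.

We use Strassen's theorem \cite{St} in the form given in \cite[Section~7.A]{SS}. Let
$\lambda,\lambda'$ be probability measures on $\R^2$ with finite first moments, and
suppose that $\int\chi\,d\lambda\le\int\chi\,d\lambda'$ for all concave nondecreasing
$\chi$. Then there is a Markov kernel $Q(\zeta',d\zeta)$ which maps $\lambda'$ to
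$\lambda$ and satisfies $\int\zeta\,Q(\zeta',d\zeta)\le\zeta'$ componentwise for
$\lambda'$-a.e.\ $\zeta'$.

Such a function $\chi$ is bounded below on $Z$, and we may truncate it from above. By
(\ref{adm}) and monotone convergence, the theorem therefore applies, after
normalization, to $\nu_k$ and the distribution of $S_k(t_k)$. Let $\rho$, $p$, $w$ and
$\zeta=(\theta,\ell)$ denote the quantities belonging to $S_k(t_k)$, and define
\[
\mu_k=\rho(x)\,Q(\zeta(x),\cdot)\,dx\in\F_{\nu_k}.
\]
Then $\rho_{\mu_k}=\rho$, $\sigma_{\mu_k}^\gamma\le p$ and $\tau_{\mu_k}\le\rho\ell$, and
\[
H(S_k(0))\ge H(S_k(t_k))=\E(\mu_k)+\int\Big(\frac12\rho|w|^2
+\frac{p-\sigma_{\mu_k}^\gamma}{\gamma-1}+\frac{\rho\ell-\tau_{\mu_k}}{r^2}\Big)dx .
\]
The three terms under the integral are nonnegative, so Theorem~\ref{ccp} applies to
$(\mu_k)$. It gives $\E(\mu_k)\to e(\nu)$, and hence these terms tend to zero in $L^1$.
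Together with the strong convergence in Theorem~\ref{ccp}, this shows that the distance
of $S_k(t_k)$ from $\mathcal M_\nu$ tends to zero along a subsequence, a contradiction.
\prfe

In case (N) we can say exactly which stars are covered. By a {\em spherical star} we
mean a spherically symmetric state with $u=0$ whose density is bounded, positive a.e.\
in a ball of finite radius, and zero outside it. Its pressure is required to be
continuous on $\R^3$ and to satisfy $\nabla p=-\rho\nabla U$.

\begin{theorem}\label{schwarz}
Consider case {\rm (N)}. Let $S_0$ be a spherical star with $\theta_0\ge\theta_\ast$ and
distribution $\nu$. Then $S_0\in\mathcal M_\nu$ if and only if $\theta_0$ is a
nondecreasing function of $|x|$ on $\{\rho_0>0\}$. In that case $\mathcal M_\nu$ consists
of the translates of $S_0$. Thus $S_0$ is stable up to translations, in the sense of
Theorem~{\rm\ref{stable}}, against perturbations without any symmetry.
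\end{theorem}

\proof
Let $S_1\in\mathcal M_\nu$; such a state exists by Theorem~\ref{ccp}. By
Lemma~\ref{reflect} we may assume that $\rho_1$ is spherically symmetric and
nonincreasing. Then $p_1$ is spherically symmetric and strictly decreasing on
$\{\rho_1>0\}$, which is a ball or all of $\R^3$. By continuity and (\ref{bound}), $p_1$
tends to zero at the boundary or at infinity, respectively. By (\ref{hoiland}),
$\theta_1$ is nondecreasing in $|x|$. This proves the ``only if'' part.

Now let $\theta_0$ be nondecreasing. We use the enclosed mass $m\in]0,M[$ as the
independent variable and denote the corresponding radius of $S_i$ by $a_i(m)$. As
functions of $m$, both $\theta_0$ and $\theta_1$ are nondecreasing and have distribution
$\nu$. So they agree a.e., and we call them $\theta$. The equilibrium conditions become
\begin{equation}\label{lagr}
\frac{4\pi}{3}a_i(m)^3=\int_0^m\theta\,p_i^{-1/\gamma}\,dm',\qquad
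p_i(m)=\frac1{4\pi}\int_m^M\frac{m'}{a_i(m')^4}\,dm' .
\end{equation}
Since $p_i$ is bounded and $a_i$ is increasing, $p_i(m)\le C(M-m)$. As $a_0(M)<\infty$,
the first equation gives
\begin{equation}\label{finite}
\int_0^M\theta(m)\,(M-m)^{-1/\gamma}\,dm<\infty .
\end{equation}

We show that $S_1$ has finite radius too. For $m<m_1<M$,
\begin{equation}\label{plow}
p_i(m)\ge\frac{m_1^2-m^2}{8\pi\,a_i(m_1)^4}.
\end{equation}
We insert this into the first equation in (\ref{lagr}), substitute $m'=m_1t$, and use
$\theta(m_1t)\le\theta(Mt)$. The result is
\[
a_1(m_1)^{3-4/\gamma}\le C\,m_1^{1-2/\gamma}\int_0^1\theta(Mt)\,(1-t^2)^{-1/\gamma}\,dt .
\]
The integral is finite by (\ref{finite}), and $3-4/\gamma>0$. So $a_1$ is bounded.

By (\ref{plow}) with $m_1\to M$, both pressures are now comparable with $M-m$. Hence
$k=\sup p_1/p_0$ is finite and positive. We conclude by a standard argument for monotone
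sublinear operators, cf.\ \cite{K}. The first equation in (\ref{lagr}) gives
$a_1\ge k^{-1/(3\gamma)}a_0$, and then the second gives $p_1\le k^{4/(3\gamma)}p_0$. Thus
$k\le k^{4/(3\gamma)}$, and $k\le1$ because $4/(3\gamma)<1$. Interchanging the two stars
we obtain $p_1=p_0$, and so $S_1=S_0$.
\prfe

The entropy may have jumps, and it may be unbounded at the surface. For example, the
theorem applies to every Lane-Emden profile $p=C\rho^{1+1/n}$ with $1/(\gamma-1)\le n<5$.
This includes Eddington's standard model $n=3$, viewed as a star made of an ideal gas with
$\gamma=5/3$.

We return to rotating stars. For general $\nu$ one cannot expect $\theta$ and $\ell$ to be
continuous, since $\nu$ may consist of atoms. The next result shows that regular
distributions produce classical solutions. It also shows that these are in general
baroclinic, that is, their rotation is not constant on cylinders.

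\begin{theorem}\label{regular}
Consider case {\rm (A)}. Let $K\subset Z$ be compact and convex with nonempty interior, and
let $\nu=g\,d\zeta$ on $K$, where $g$ is positive and H\"older continuous on $K$. Let
$S\in\mathcal M_\nu$ have the plane of symmetry $z=0$. Then $\rho$, $u$, $\theta$ and $p$
are of class $C^1$ on $\{p>0,\ r>0,\ z\neq0\}$. If $\partial K$ contains no line segment,
then $u_\varphi$ is not a function of $r$ alone on this set.
\end{theorem}

\proof
By (\ref{pi}) and (\ref{force}), $\Pi$ and $\zeta$ are even in $z$. Let
$\Omega=\{(r,z)\mid r,z>0,\ \Pi>0\}$. We have $\partial_z\Pi=-\partial_zU/\theta$ a.e.\ in
$\Omega$, and this is locally bounded away from zero by Lemma~\ref{reflect}. Elsewhere
$\partial_z\Pi=0$ a.e. As the star has compact support, the map $y=(\Pi,r^{-2})$ is a
locally bi-Lipschitz homeomorphism of $\Omega$ onto the open set
\[
Y=\{y\mid y_2>0,\ 0<y_1<\Pi(y_2^{-1/2},0)\}.
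\]
Counting both halves of the star, it carries $\rho\,dx$ to $f\,dy$ with
$f=2\pi r^4\sigma/\partial_zU$. Since $\rho$ is bounded, $\nabla U$ is locally H\"older
continuous. So $f$ is positive and locally H\"older continuous on $Y$.

The function
\[
\Psi(y)=\inf_{\zeta\in K}\big(\zeta\cdot y-B(\zeta)\big)
\]
is concave on $\R^2$, and its superdifferential $\partial\Psi$ takes values in $K$. By
(\ref{euler}), the infimum at $y(x)$ is attained at $\zeta(x)$. Therefore
$\zeta=\nabla\Psi\circ y$ a.e., and $\nabla\Psi$ carries $f\,dy$ to $\nu$. The slopes which
belong to $\partial\Psi$ at more than one point form a Lebesgue null set. It follows, as in
\cite{C}, that
\[
\int_{\partial\Psi(E)}g\,d\zeta=\int_Ef\,dy
\]
for Borel sets $E\subset Y$. Thus the Monge-Amp\`ere measure of $-\Psi$ is, locally in $Y$,
bounded above and below by positive multiples of Lebesgue measure.

We use three results on convex Alexandrov solutions, see \cite[Chapters~2 and~4]{F}. In two
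dimensions, a positive lower bound on the measure implies strict convexity. A strictly convex
solution with two-sided bounds is of class $C^{1,\alpha}_{\rm loc}$ for some $\alpha>0$. If in
addition the density of the measure is H\"older continuous, the solution is of class $C^2$.
The first two results give $\Psi\in C^{1,\alpha}_{\rm loc}(Y)$. The density is then the
H\"older continuous function $f/g(\nabla\Psi)$, so $\Psi\in C^2(Y)$ and $\det D^2\Psi>0$.

In particular, $\nabla\Psi$ maps $Y$ into the interior of $K$, and $\ell>0$. Since $\zeta$ is
continuous on $\Omega$, (\ref{force}) gives $\Pi\in C^1(\Omega)$. Then
$\zeta=\nabla\Psi\circ y$, $p$, $\rho=\sigma/\theta$ and $u_\varphi$ are of class $C^1$.

Now suppose that $\partial K$ contains no segment and that $\ell$ depends only on $r$. On a
rectangle $]0,b[\times I\subset Y$ we then have $\partial_1\partial_2\Psi=0$. So
$\nabla\Psi=(\theta(y_1),\ell(y_2))$ there, with strictly decreasing functions $\theta$ and
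$\ell$. Let $\theta^+=\lim_{y_1\to0}\theta(y_1)$. The open segment $\{\theta^+\}\times\ell(I)$
lies in $K$, and hence in the interior of $K$. The labels $(\theta',\ell(y_2))$ with
$\theta'>\theta^+$ and $y_2\in I$ therefore have positive $\nu$-measure, and one of them equals
$\nabla\Psi(y')$ for some $y'\in Y$. For $y=(y_1,y_2)$ with $0<y_1<\min\{b,y_1'\}$ we obtain
\[
\big(\nabla\Psi(y')-\nabla\Psi(y)\big)\cdot(y'-y)=\big(\theta'-\theta(y_1)\big)(y_1'-y_1)>0 .
\]
This contradicts the concavity of $\Psi$.
\prfe

Some questions are left open. We do not know whether rotating minimizers are unique up to
shifts, which is why Theorem~\ref{stable} refers to the set $\mathcal M_\nu$ in case (A). We have
not studied regularity across the equatorial plane. Finally, perturbations of rotating stars
without axial symmetry are outside the scope of the method, because they do not conserve the
distribution of $\ell$.

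\end{document}
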